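\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\se}{\mathsf{e}}

\title{The Energy Identity for Non-collapsed Polarized K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the energy identity conjectured by Naber for non-collapsed limits of
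polarized K\"ahler manifolds with bounded Ricci curvature, in every dimension.
At almost every singular point, the density of the $L^2$ curvature that
concentrates there is the total energy of a finite tree of four-dimensional ALE
orbifolds, and is an explicit function of the local group. As an application,
the limiting curvature measure of a non-collapsed sequence of polarized
K\"ahler-Einstein manifolds is determined by the limit space. The proof combines
differential characters on four-dimensional slices with a parabolic
regularization which produces small primitives of the K\"ahler form across the
almost-singular set.
\end{abstract}

\maketitle

\section{Introduction}

Suppose $(M_i^n,g_i,p_i)$ are complete Riemannian manifolds satisfying
\begin{equation}\label{eq:bounds}
|Rc_{g_i}|\le n-1,\qquad |B(p_i,1)|\ge v>0,
\end{equation}
which converge in the pointed Gromov-Hausdorff sense to $(X,d,p)$. The singular
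set $\cS\subseteq X$ is closed and has codimension at least four
\cite{CC97,CCT,CN}. Jiang and Naber \cite{JN} showed that $\cS$ is
$(n-4)$-rectifiable and that $\int_{B(x,r)}|Rm|^2\le Cr^{n-4}$ locally uniformly.
After passing to a subsequence, we therefore have
\begin{equation}\label{eq:mu}
|Rm_{g_i}|^2dg_i\rightharpoonup\mu,\qquad \mu|_{\cS}=e(x)\,\cH^{n-4}|_{\cS}
\end{equation}
for some locally bounded function $e$. When $n=4$, the number $e(x)$ is the total
energy of a finite tree of Ricci-flat ALE orbifolds which bubble off at $x$
\cite{And89,BKN,Ban,AC}. Naber \cite{Nab} conjectured that such an \emph{energy
identity} holds at almost every singular point in higher dimensions as well. The
corresponding statements for stationary Yang-Mills connections and harmonic maps
are theorems of Naber and Valtorta \cite{NV1,NV2}. Their proofs rely on a
monotonicity formula for the energy, which is not available here. Thus energy
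might be lost in necks, and it might also be carried by blowup limits which do
not split a factor of $\R^{n-4}$.

The purpose of this article is to exclude both possibilities in the polarized
K\"ahler case. We call a sequence of K\"ahler manifolds \emph{polarized} if the
periods of the K\"ahler forms $\omega_i$ lie in $a_i\Z$, where $\inf_ia_i>0$.
Throughout, $n=2m\ge6$ is the real dimension and $|Rm|^2=\sum R_{abcd}^2$.

\begin{Definition}\label{def:tree}
An \emph{ALE space} is a complete Ricci-flat K\"ahler orbifold $Z$ of complex
dimension two, with finitely many singular points $q$ modeled on $\C^2/\Gamma_q$,
which is asymptotic to a flat cone $\C^2/\Gamma_\infty(Z)$. Its energy is
$E(Z):=\int_Z|Rm|^2$.

A \emph{bubble} at $x\in X$ is a non-flat ALE space $Z$, together with points
$x_i\to x$ and scales $r_i\to0$, such that
$(M_i,r_i^{-2}g_i,x_i)\to\R^{n-4}\times Z$ along a subsequence. A \emph{bubble
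tree} at $x$ is a finite rooted tree of bubbles at $x$ in which the children of
each $Z$ correspond bijectively to its singular points. The child at $q$ is
required to be a bubble at $(0,q)$ of the rescaled sequence defining $Z$, and to
be asymptotic to $\C^2/\Gamma_q$.
\end{Definition}

If $\Gamma\le U(2)$ is a finite group acting freely on $\mathbb S^3$, and
$e^{\sqrt{-1}\theta_1(\gamma)},e^{\sqrt{-1}\theta_2(\gamma)}$ are the eigenvalues
of $\gamma\in\Gamma$, we set
\begin{equation}\label{eq:e}
\se(\Gamma):=\frac{96\pi^2}{|\Gamma|}\sum_{\gamma\ne1}
\Big(1-\cot\frac{\theta_1(\gamma)}2\cot\frac{\theta_2(\gamma)}2\Big).
\end{equation}

\begin{Theorem}\label{thm:main}
Let $(M_i,g_i,J_i,p_i)$ be a polarized sequence of complete K\"ahler manifolds
satisfying \eqref{eq:bounds} and \eqref{eq:mu}. For $\cH^{n-4}$-almost every
$x\in\cS$, let $\C^{m-2}\times\C^2/\Gamma_x$ be a tangent cone at $x$, with its
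limiting complex structure. Then there is a bubble tree $Z_1,\dots,Z_N$ at $x$,
whose root is asymptotic to $\C^2/\Gamma_x$, such that
\[
e(x)=\sum_{j=1}^NE(Z_j)
=32\pi^2\Big(1+\sum_{j=1}^Nb_2(Z_j)-\frac1{|\Gamma_x|}\Big)=\se(\Gamma_x).
\]
\end{Theorem}

\begin{Remark}
The hypotheses include all K\"ahler-Einstein metrics with nonzero Einstein
constant which satisfy \eqref{eq:bounds}, as well as polarized Calabi-Yau metrics
and exact K\"ahler metrics. Formula \eqref{eq:e} gives $48\pi^2$ for
$\Gamma=\{\pm1\}$, which is the energy of the Eguchi-Hanson metric, and half of
this for the group generated by $\sqrt{-1}\,\mathrm{Id}$.
\end{Remark}

\begin{Remark}
We do not settle the conjecture for general Riemannian manifolds, or for K\"ahler
manifolds without a polarization. The polarization is used only in Lemma
\ref{lem:primitive}, but that lemma is false without it, because $\omega_i$ may
have small nonzero periods on the bubbles.
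\end{Remark}

Theorem \ref{thm:main} is a consequence of the following statement about
sequences which converge to a flat cone. Admissible sequences are defined in
Section \ref{sec:prelim}.

\begin{Theorem}\label{thm:cone}
Let $(M_i,g_i,J_i,p_i)$ be an admissible sequence converging to
$\C^{m-2}\times\C^2/\Gamma$, based at the vertex, where $\Gamma\neq\{1\}$ acts
freely on $\mathbb S^3$. Suppose that the periods of $\omega_i$ lie in $A_i\Z$,
where $A_i\to\infty$. Then
\[
|Rm_{g_i}|^2dg_i\rightharpoonup\se(\Gamma)\,\cH^{n-4}|_{\C^{m-2}\times\{0\}}.
\]
Moreover, there is a bubble tree $Z_1,\dots,Z_N$ at the vertex, whose root is
asymptotic to $\C^2/\Gamma$, such that
$\se(\Gamma)=\sum_jE(Z_j)=32\pi^2(1+\sum_jb_2(Z_j)-|\Gamma|^{-1})$.
\end{Theorem}

As an application, we can identify the whole limit measure in the Einstein case.

\begin{Corollary}\label{cor:KE}
In the setting of Theorem \ref{thm:main}, suppose that $Rc_{g_i}=\lambda_ig_i$
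with $\lambda_i\to\lambda$. Then
\[
\mu=|Rm|^2dg|_{X\setminus\cS}+\se(\Gamma_x)\,\cH^{n-4}|_{\cS}.
\]
If the $M_i$ are closed and have uniformly bounded diameter, then
\[
\lim_{i\to\infty}\frac{16\pi^2}{(m-2)!}\int_{M_i}(2c_2-c_1^2)\wedge\omega_i^{m-2}
=\int_{X\setminus\cS}\big(|Rm|^2-2n\lambda^2\big)dg
+\int_{\cS}\se(\Gamma_x)\,d\cH^{n-4}.
\]
\end{Corollary}

The closest earlier results are the following. Cheeger, Colding and Tian
\cite{CCT} evaluated differential characters on the boundaries of
four-dimensional slices to prove an $\epsilon$-regularity theorem, which gives a
positive lower bound for $e$. Cheeger and Tian \cite{CT} used the
anti-self-duality of the curvature under special holonomy to study the currents
on $\cS$ obtained as limits of characteristic forms. For polarized
K\"ahler-Einstein metrics, $X$ is a normal variety by Donaldson and Sun \cite{DS},
and Sun \cite{Sun} proved that bubbling along a fixed sequence of basepoints
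terminates after finitely many steps. The bubbles considered there need not split.
We know of no earlier class of manifolds with $n>4$ for which the energy identity
was established.

Our strategy is adapted from the proof by Fluck and Hallgren \cite{FH} of
$\epsilon$-regularity for K\"ahler Ricci flows. They carry the slicing argument of
\cite{CCT} through the almost-singular region by replacing the relevant functions
with solutions of a heat equation. Such solutions are controlled at every point by
their behavior on the regular set. We use both parts of this idea, for different
purposes.

First, we apply parabolic regularization to a trivialization of the polarizing
line bundle which is initially defined only on the regular set. The regularized
section does not vanish near the singular set, and it yields a uniformly small
primitive for the difference between $\omega_i$ and the K\"ahler form of the
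Euclidean factor (Lemma \ref{lem:primitive}). This shows that the energy measure
is close in total variation to the Pontryagin form of the slices, integrated over
the base (Proposition \ref{prop:calibrated}). The error has the same scaling as
the energy. Hence we can find a slice along which it is small at all scales, and
then every blowup along that slice which carries energy must split.

Second, differential characters show that the energy concentrating at any stage
of the bubbling lies in a fixed discrete subgroup of $\R$ (Lemma
\ref{lem:slices}). We choose each new scale so that less than one step of this
subgroup is lost, and conclude that nothing is lost. No estimate on the necks is
needed. The selection of a slice by a maximal function is familiar from \cite{LR},
and the selection of scales from \cite{DT}.

The article is organized as follows. Section \ref{sec:prelim} collects the
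results we use about limit spaces, heat kernels and characteristic forms. Section
\ref{sec:reg} contains the parabolic regularizations. In Section \ref{sec:slices}
we compute the energy of slices. Theorem \ref{thm:cone} is proved in Section
\ref{sec:proof}, and Theorem \ref{thm:main} and Corollary \ref{cor:KE} in Section
\ref{sec:defect}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $k:=n-4$, and let $B^k(r)\subseteq\R^k$ be the Euclidean ball centered at
the origin. The symbol $o(1)$ refers to the limit $i\to\infty$. Constants $C$ may
change between lines and never depend on $i$. We pass to subsequences without
relabeling, and often omit the index $i$ from $g$, $Rm$ and $\omega$. Convergence
of K\"ahler manifolds always includes convergence of the complex structures on the
regular set.

\subsection{Non-collapsed Limits}\label{sec:limits}
A sequence of complete pointed K\"ahler manifolds is \emph{admissible} if
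$|Rc_{g_i}|\le\delta_i\to0$, and if there is $v>0$ such that
$\liminf_i|B(p_i,R)|\ge vR^n$ for all $R>0$. By volume comparison, if $d(x_i,p_i)$
is bounded and $r_i\le1$, then $(M_i,r_i^{-2}g_i,x_i)$ is admissible with the same
$v$. We use the following facts about an admissible sequence with limit $Y$.

\begin{enumerate}
\item[(F1)] The regular set of $Y$ is open, dense, and is a smooth Ricci-flat
K\"ahler manifold. On its compact subsets there are smooth embeddings $\psi_i$
into $M_i$, compatible with the Gromov-Hausdorff convergence, such that
$\psi_i^*g_i\to g$ in $C^{1,\alpha}$ and in $W^{2,p}$ for all $\alpha<1$ and
$p<\infty$ \cite{And90,CC97}. The $W^{2,p}$ convergence is strong because
$\delta_i\to0$.

\item[(F2)] For all $R$, we have $\limsup_i\int_{B(p_i,R)}|Rm|^2\le C(v)R^k$. The
singular set of $Y$ has $\cH^k$-measure at most $C(v)R^k$ in any ball of radius
$R$ \cite{JN}.

\item[(F3)] If $Y=\R^k\times Z$, then $Z$ is an ALE space, possibly flat, and all
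of its groups $\Gamma_q,\Gamma_\infty$ have order at most some $N_0=N_0(v)$.

Indeed, by (F2), $Z$ has finite energy and finitely many singular points. Its
tangent cones, at points and at infinity, are flat cones over space forms
\cite{CN}, so the removable singularity and ALE theorems of \cite{BKN} apply.
Unless $Z=\R^4$, its regular set has no nonzero parallel vector field, since such
a field would force $\Gamma_\infty$ to be trivial. Thus the splitting is preserved
by $J$.

\item[(F4)] If $Y=\C^{m-2}\times\C^2/\Gamma$, based at the vertex, with $\Gamma$
acting freely on $\mathbb S^3$, and if $\int_{B(p_i,1)}|Rm|^2\to0$, then $\Gamma$
is trivial \cite{CCT}; see also \cite{CD}.
\end{enumerate}

\subsection{Heat Kernels}
Let $P_t$ be the heat semigroup of a complete manifold with $|Rc|\le\delta\le1$,
and let $K$ be its kernel. For $t\le1$ we have
$|\nabla P_tf|\le e^{\delta t}P_t|\nabla f|$ and
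\begin{equation}\label{eq:gauss}
K(x,y,t)+t|\partial_tK(x,y,t)|\le\frac{C}{|B(x,\sqrt t)|}e^{-d^2(x,y)/5t},
\end{equation}
together with a Gaussian lower bound for $K$ \cite{LY,SC}. In particular,
$|\Delta P_1\ell|+|\nabla\Delta P_1\ell|\le C$ for every $1$-Lipschitz function
$\ell$. Heat kernels converge under non-collapsed Gromov-Hausdorff convergence
\cite{CC00,Ding}. Finally, if $|\nabla f|\le2$ and $|\nabla\Delta f|\le\Lambda$,
then Bochner's formula and the minimality of the heat kernel, applied to
$4-|\nabla f|^2$, give
\begin{equation}\label{eq:bochner}
|\nabla f|^2+2\int_0^tP_\tau|\nabla^2f|^2\,d\tau\le P_t|\nabla f|^2+C(\Lambda+\delta)t.
\end{equation}

\subsection{Characteristic Forms and Differential Characters}
Let $R_{ab}$ be the curvature $2$-forms in an orthonormal frame, and set
\[
Q:=-16\pi^2p_1=-2\sum_{a,b}R_{ab}\wedge R_{ab}.
\]
This is a closed, scale invariant $4$-form. Note that $|Rm|^2=2\sum|R_{ab}|^2$.
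For any simple $k$-form $\Phi$, it follows that
\begin{equation}\label{eq:simple}
|Q\wedge\Phi|\le|\Phi|\,|Rm|^2.
\end{equation}
On a K\"ahler manifold, set $\Omega:=\omega^{m-2}/(m-2)!$. Every real $(1,1)$-form
$\alpha$ satisfies
$\alpha\wedge\alpha\wedge\Omega=((\operatorname{tr}_\omega\alpha)^2-|\alpha|^2)dg$,
so
\begin{equation}\label{eq:kahler}
Q\wedge\Omega=\big(|Rm|^2-2|Rc|^2\big)dg.
\end{equation}

To a metric connection $\nabla$ on a real vector bundle, Cheeger and Simons
\cite{CS} associate a differential character $\widehat p_1$. We write
$\widehat Q(\nabla):=-16\pi^2\widehat p_1$, which maps smooth $3$-cycles to
$\R/16\pi^2\Z$. It is natural under pullback, and
$\widehat Q(\nabla)(\partial\Sigma)\equiv\int_\Sigma Q$ for any $4$-chain $\Sigma$.
If $\nabla+A$ is another metric connection and $F$ is the curvature of $\nabla$,
then
\begin{equation}\label{eq:CS}
Q(\nabla+A)-Q(\nabla)=d\,\mathrm{CS}(A),\qquad
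\widehat Q(\nabla+A)(S)-\widehat Q(\nabla)(S)\equiv\int_S\mathrm{CS}(A),
\end{equation}
where
$\mathrm{CS}(A)=2\operatorname{tr}(2A\wedge F+A\wedge d^\nabla A+\frac23A\wedge A\wedge A)$.
On a closed $3$-manifold $S$, the quadratic term is bounded by
$C\|A\|_{H^{1/2}}^2\le C\|A\|_{C^{2/3}}^2$. Thus $\int_S\mathrm{CS}(A)\to0$
whenever $A\to0$ in $C^{2/3}$.

\subsection{The Energy of an ALE Space}

\begin{Lemma}\label{lem:ALE}
Every ALE space $Z$ satisfies
\begin{align}
\frac{E(Z)}{32\pi^2}&=b_2(Z)+\Big(1-\frac1{|\Gamma_\infty|}\Big)
-\sum_q\Big(1-\frac1{|\Gamma_q|}\Big),\label{eq:GB}\\
E(Z)&=\se(\Gamma_\infty)-\sum_q\se(\Gamma_q).\label{eq:telescope}
\end{align}
\end{Lemma}

\begin{proof}
This computation is standard; compare \cite{Nak}. Volume comparison on the
universal orbifold cover gives $b_1=0$. Since $Z$ has one end, duality then gives
$b_3=0$. So \eqref{eq:GB} is the orbifold Chern-Gauss-Bonnet formula.

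The space $H^2(Z;\R)$ is represented by $L^2$ harmonic forms \cite{HHM}. As $W^+$
and the scalar curvature vanish, the self-dual ones are parallel, and hence zero.
The signature of $Z$ is therefore $-b_2(Z)$. Set
$\eta(\Gamma):=-|\Gamma|^{-1}\sum_{\gamma\ne1}\cot\frac{\theta_1}2\cot\frac{\theta_2}2$.
By \eqref{eq:kahler}, the signature formula \cite{APS,Kaw} reads
\[
-b_2(Z)=-\frac{E(Z)}{48\pi^2}+\sum_q\eta(\Gamma_q)-\eta(\Gamma_\infty).
\]
Eliminating $b_2(Z)$ and using
$\se(\Gamma)=96\pi^2(1-|\Gamma|^{-1}+\eta(\Gamma))$ gives \eqref{eq:telescope}.
\end{proof}

\section{Parabolic Regularization Near a Flat Cone}\label{sec:reg}

\begin{Definition}\label{def:split}
Consider an admissible sequence with smooth maps
$u_i=(u_i^1,\dots,u_i^k):M_i\to\R^k$ satisfying
\begin{equation}\label{eq:u}
|\nabla u_i^a|\le1,\qquad|\Delta u_i^a|+|\nabla\Delta u_i^a|\le C
\quad\text{on }M_i.
\end{equation}
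We say that the sequence is \emph{split} if it converges to some $\R^k\times Z$
and $u_i$ converges locally uniformly to the projection onto $\R^k$. Set
\[
\Phi_i:=du_i^1\wedge\dots\wedge du_i^k,\qquad
\sigma_i:=|Rm|^2dg_i-Q\wedge\Phi_i.
\]
A split sequence is \emph{calibrated} if $\sigma_i(B(p_i,R))\to0$ for every
$R<\infty$.
\end{Definition}

By \eqref{eq:simple}, we have
\begin{equation}\label{eq:sigma}
0\le(1-|\Phi_i|)|Rm|^2dg_i\le\sigma_i\le2|Rm|^2dg_i.
\end{equation}
The \emph{rescaling at} $(x_i,r_i)$ is the sequence $(M_i,r_i^{-2}g_i,x_i)$ with
the maps $r_i^{-1}(u_i-u_i(x_i))$. This operation preserves \eqref{eq:u} and the
function $|\Phi_i|$. It multiplies both $\sigma_i$ and the energy measure by
$r_i^{-k}$.

For a split sequence, Schauder estimates in harmonic coordinates show that
$u_i\circ\psi_i$ converges to the projection in $C^{2,\alpha}$ on the regular set.
After a small correction of $\psi_i$, which does not affect (F1), we may and will
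assume that $u_i\circ\psi_i$ equals the projection. In particular, every point of
$\{0\}\times Z$ is a limit of points of $u_i^{-1}(0)$. This is clear at regular
points, and follows by density at the others.

The next lemma says that the value of $|\Phi_i|$ at a single point detects
splitting.

\begin{Lemma}\label{lem:split}
Consider the rescaling at $(x_i,r_i)$ of a split sequence, where $d(x_i,p_i)$ is
bounded and $r_i\to0$. If there are points $y_i\in B(x_i,Cr_i)$ with
$|\Phi_i|(y_i)\to1$, then a subsequence of the rescaling is split.
\end{Lemma}

\begin{proof}
We work in the rescaled metric, where $\Delta u_i$ and $\nabla\Delta u_i$ tend to
zero uniformly. Since $|\nabla u_i^a|\le1$ and $|\Phi_i|(y_i)\to1$, we have
$\langle\nabla u_i^a,\nabla u_i^b\rangle(y_i)\to\delta_{ab}$. Evaluate
\eqref{eq:bochner} at $y_i$ with $t=1$. Taking $f=u_i^a$ gives
\[
P_1(1-|\nabla u_i^a|^2)(y_i)+\int_0^1P_\tau|\nabla^2u_i^a|^2(y_i)\,d\tau\to0.
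\]
Taking $f=u_i^a\pm u_i^b$ with $a\neq b$ then gives
$P_1\langle\nabla u_i^a,\nabla u_i^b\rangle(y_i)\to0$. By the lower bound for $K$,
we have $\nabla^2u_i^a\to0$ in $L^2$ on balls of any fixed radius. By the
Poincar\'e inequality, each $\langle\nabla u_i^a,\nabla u_i^b\rangle$ subconverges
to a constant in $L^1_{\mathrm{loc}}$, and the limits above identify this constant
as $\delta_{ab}$. The functional form of the almost splitting theorem
\cite{CC96,CN}, applied to the harmonic replacements of $u_i^a$, completes the
proof.
\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:cone}.
Let $o$ be the vertex of the limit, and let $\varrho$ be the distance to
$\C^{m-2}\times\{0\}$. Let $z^1,\dots,z^k$ be real linear coordinates such that
$z^{2a-1}+\sqrt{-1}z^{2a}$ are unitary coordinates on $\C^{m-2}$. Choose
$1$-Lipschitz functions $\ell_i^a$ and $\varrho_i$ on $M_i$ which converge locally
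uniformly to $z^a$ and $\varrho$. We define
\[
u_i^a:=e^{-\delta_i}P_1\ell_i^a.
\]
These functions satisfy \eqref{eq:u}, and they converge to $P_1z^a=z^a$. They are
a static version of the strong splitting maps used in \cite{FH}, and they make the
sequence split. Set
\[
\omega_H:=\sum_{a=1}^{m-2}du_i^{2a-1}\wedge du_i^{2a},\qquad\text{so that}\qquad
\Phi_i=\frac{\omega_H^{m-2}}{(m-2)!}.
\]

The following lemma is the main analytic step. The use of a tensor power to
trivialize the line bundle on the regular set is borrowed from \cite{DS}.

\begin{Lemma}\label{lem:primitive}
For every $R\ge1$ there is $C<\infty$ with the following property. If $t>0$ is
sufficiently small and $i$ is sufficiently large depending on $t$, then there is a
smooth $1$-form $\beta_i$ on $U_i:=B(p_i,2R)\cap\{\varrho_i<2\sqrt t\}$ such that
\[
d\beta_i=\omega_i-\omega_H,\qquad|\beta_i|\le C\sqrt t.
\]
\end{Lemma}

\begin{proof}
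By the assumption on the periods, there is a Hermitian line bundle on $M_i$ with a
unitary connection of curvature $-2\pi\sqrt{-1}\omega_i/A_i$. Since
$A_i\to\infty$, it has a tensor power $L_i$, with exponent divisible by $|\Gamma|$,
whose curvature is $-\sqrt{-1}\kappa_i\omega_i$ with $\kappa_i\to1$. Add the form
$\sqrt{-1}\kappa_i\sum_au_i^{2a-1}du_i^{2a}$ to the connection. We obtain a
unitary connection $\nabla$ on $L_i$ whose curvature satisfies, on all of $M_i$,
\begin{equation}\label{eq:F}
F=-\sqrt{-1}\kappa_i(\omega_i-\omega_H),\qquad|F|\le C,\qquad
|\operatorname{div}F|\le C|\nabla^2u_i|.
\end{equation}

\begin{Claim}\label{claim:initial}
For large $i$ there is a smooth, compactly supported section $s_0$ of $L_i$ such
that $|s_0|\le1$ and
\[
P_t|\nabla s_0|^2+P_t(1-|s_0|^2)\le Ct\quad\text{on }U_i.
\]
\end{Claim}

\begin{proof}
Set $\epsilon:=t^{3/2}$. Let $D$ be a compact smooth domain in the regular set of
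the cone which contains $B(o,4R)\cap\{\varrho\ge\epsilon\}$ and is homotopy
equivalent to $\mathbb S^3/\Gamma$. The group $H^2(D;\Z)$ is annihilated by
$|\Gamma|$, so $\psi_i^*L_i$ has a unit section $\xi_i$ over $D$. Write
$\nabla\xi_i=-\sqrt{-1}\kappa_ib_i\otimes\xi_i$. Then
$db_i=\psi_i^*(\omega_i-\omega_H)$ converges uniformly to the K\"ahler form of the
factor $\C^2/\Gamma$. That form has a primitive $b$ with $|b|\le\varrho$. Since
$H^1(D;\R)=0$, the Hodge decomposition on $D$ shows that $b_i-b$ is the sum of an
exact form and a form tending to zero in $L^2$. After changing the phase of
$\xi_i$, we may therefore assume that $b_i\to b$ in $L^2(D)$.

Choose a smooth function $0\le f\le1$, supported in the interior of $D$, which
equals $1$ on $B(o,3R)\cap\{\varrho\ge2\epsilon\}$. We can arrange that
$|\nabla f|\le C\epsilon^{-1}$ on $\{\varrho\le2\epsilon\}$ and $|\nabla f|\le C$
elsewhere. Let $s_0$ be the section corresponding to $f\xi_i$ under $\psi_i$.

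Suppose that $x_i\in U_i$ converge to $x$, so that $\varrho(x)\le2\sqrt t$. By
\eqref{eq:gauss} and volume convergence,
\begin{align*}
\limsup_{i\to\infty}P_t\big(|\nabla s_0|^2+1-|s_0|^2\big)(x_i)
&\le Ct^{-n/2}\int e^{-d^2(x,\cdot)/5t}\big(|\nabla f|^2+\varrho^2+1-f^2\big)\\
&\le C\big(\epsilon^2t^{-2}+t\big)\le Ct.
\end{align*}
Here the region $\{\varrho\le2\epsilon\}$ has Gaussian weight at most
$C\epsilon^4t^{-2}$. The complement of $B(o,3R)$ contributes an exponentially small
term to the integral away from that region.
\end{proof}

Let $s_\tau:=e^{-\tau\nabla^*\nabla}s_0$ be the solution of the heat equation for
sections of $L_i$. Then $|s_\tau|\le P_\tau|s_0|\le1$, and
\begin{equation}\label{eq:modulus}
(\partial_\tau-\Delta)|s_\tau|^2=-2|\nabla s_\tau|^2.
\end{equation}
Commuting $\nabla$ with the heat operator produces the terms $Rc*\nabla s$,
$F*\nabla s$ and $(\operatorname{div}F)s$. By \eqref{eq:F} and Kato's inequality,
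we thus have, in the weak sense,
\[
(\partial_\tau-\Delta)|\nabla s_\tau|\le C|\nabla s_\tau|+C|\nabla^2u_i|.
\]
Since $\nabla s_\tau$ is bounded in $L^2$, the comparison principle on the complete
manifold $M_i$ applies. For $\tau\le1$ it gives
\[
|\nabla s_\tau|\le CP_\tau|\nabla s_0|+C\int_0^\tau P_{\tau'}|\nabla^2u_i|\,d\tau'.
\]
By \eqref{eq:u} and \eqref{eq:bochner}, we have
$\int_0^1P_{\tau'}|\nabla^2u_i|^2d\tau'\le C$ everywhere. The Cauchy-Schwarz
inequality now yields
\begin{equation}\label{eq:grad}
|\nabla s_\tau|^2\le CP_\tau|\nabla s_0|^2+C\tau\quad\text{on }M_i.
\end{equation}
In particular, $|\nabla s_t|^2\le Ct$ on $U_i$, by Claim \ref{claim:initial}.
Inserting \eqref{eq:grad} into \eqref{eq:modulus}, we also get, on $U_i$,
\[
1-|s_t|^2=P_t(1-|s_0|^2)+2\int_0^tP_{t-\tau}|\nabla s_\tau|^2d\tau
\le Ct+Ct\,P_t|\nabla s_0|^2\le Ct.
\]
Thus $|s_t|\ge\frac12$ on $U_i$ if $t$ is small. Define the real form $\beta_i$ by
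$\nabla s_t=(d\log|s_t|-\sqrt{-1}\kappa_i\beta_i)\otimes s_t$. Then
$d\beta_i=\omega_i-\omega_H$ by \eqref{eq:F}, and
$|\beta_i|\le C|\nabla s_t|\le C\sqrt t$.
\end{proof}

\begin{Proposition}\label{prop:calibrated}
Under the hypotheses of Theorem \ref{thm:cone}, the sequence $(M_i,g_i,p_i,u_i)$
is calibrated.
\end{Proposition}

\begin{proof}
The form $\Theta:=\frac1{(m-2)!}\sum_{j=0}^{m-3}\omega_i^j\wedge\omega_H^{m-3-j}$
is closed and bounded, and $\Omega-\Phi_i=(\omega_i-\omega_H)\wedge\Theta$. By
\eqref{eq:kahler},
\[
\sigma_i=(\omega_i-\omega_H)\wedge\Theta\wedge Q+2|Rc|^2dg_i.
\]
Fix $R\ge1$ and a small $t>0$. Let $\vartheta_i$ be a cutoff function supported in
$B(p_i,2R)$, equal to $1$ on $B(p_i,R)$, with $|\nabla\vartheta_i|\le2$. Let
$\chi_i$ be a Lipschitz cutoff function of $\varrho_i$, with a profile independent
of $i$, which equals $1$ on $\{\varrho_i\le\sqrt t/2\}$ and is supported in
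$\{\varrho_i\le\sqrt t\}$.

The cone is flat, so by (F1) the energy of
$B(p_i,2R)\cap\{\varrho_i\ge\sqrt t/2\}$ tends to zero. By \eqref{eq:sigma}, the
same holds for its $\sigma_i$-measure. Stokes' theorem and Lemma
\ref{lem:primitive} now give
\begin{align*}
\sigma_i(B(p_i,R))
&\le\int\vartheta_i\chi_i\,d\beta_i\wedge\Theta\wedge Q+o(1)
=-\int d(\vartheta_i\chi_i)\wedge\beta_i\wedge\Theta\wedge Q+o(1)\\
&\le C\sqrt t\int_{B(p_i,2R)}|Rm|^2+o(1).
\end{align*}
In the last step, the term containing $d\chi_i$ tends to zero because it is
supported where the energy tends to zero. We conclude by using (F2) and letting
$t\to0$.
\end{proof}

\section{The Energy of the Slices}\label{sec:slices}

Consider any calibrated sequence, with limit $\R^k\times Z$. By (F2), we may
assume that its energy measures converge. Let $q\in Z$ be a singular point, let
$\rho>0$ be small, and set $S_\rho:=\partial B(q,\rho)$. For $R>0$ and large $i$,
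the hypersurface $\psi_i(\overline{B^k(R)}\times S_\rho)$ cuts off a compact region
\[
T_i=T_i(q,\rho,R)\subseteq\{|u_i|\le R\}
\]
which converges to $\overline{B^k(R)}\times\overline{B(q,\rho)}$. Because $u_i$
converges uniformly, including at almost-singular points, the slice
$\Sigma_{i,z}:=T_i\cap u_i^{-1}(z)$ is a compact $4$-manifold with boundary
$\psi_i(\{z\}\times S_\rho)$ for every regular value $z\in B^k(R)$. We orient it
using $\Phi_i$.

\begin{Lemma}\label{lem:slices}
The energy measures converge to $dz\otimes\mu_Z$, where
\[
\mu_Z=|Rm_Z|^2dg_Z+\sum_qe_q\delta_q,\qquad 0<e_q\in\frac{16\pi^2}{|\Gamma_q|}\Z,
\]
and the sum is over the singular points of $Z$. Moreover, uniformly over regular
values $z\in B^k(R)$,
\begin{equation}\label{eq:slice}
\int_{\Sigma_{i,z}}Q=\mu_Z(B(q,\rho))+o(1).
\end{equation}
\end{Lemma}

\begin{proof}
On the regular set, the convergence of the energy measures follows from (F1).
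Since $\sigma_i\to0$, we also see that the form $Q_Z$ of $Z$ equals
$|Rm_Z|^2dg_Z$ with the orientation of the slices.

Near $\overline{B^k(R)}\times S_\rho$, identify the metrics $\psi_i^*g_i$ and $g$
on the tangent bundle by the positive symmetric isometry between them. The
Levi-Civita connection of $\psi_i^*g_i$ becomes $\nabla+A_i'$, where $\nabla$ is
the limit connection and $A_i'\to0$ in $C^{2/3}$. Hence
$c_i(z):=\int_{\{z\}\times S_\rho}\mathrm{CS}(A_i')$ tends to zero uniformly in
$z$. Define
\[
n_i(z):=\int_{\Sigma_{i,z}}Q-c_i(z)-\int_{B(q,\rho)}Q_Z.
\]

We first show that $n_i(z)$ is independent of the regular value $z$. Join two
regular values by a path $\gamma\subseteq B^k(R)$ transverse to $u_i$, and apply
Stokes' theorem to the closed form $Q$ on $T_i\cap u_i^{-1}(\gamma)$. The lateral
boundary is $\psi_i(\gamma\times S_\rho)$, where the form is
$Q_Z+d\,\mathrm{CS}(A_i')$. The first summand vanishes on $\gamma\times S_\rho$,
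and the second contributes the difference of the two values of $c_i$. So
$n_i(z)=n_i$ is constant.

Next, by \eqref{eq:CS} and the behavior of $\widehat Q$ on boundaries,
\[
n_i\equiv\widehat Q(\nabla)(\{z\}\times S_\rho)-\int_{B(q,\rho)}Q_Z
\mod16\pi^2\Z.
\]
The cycle $|\Gamma_q|S_\rho$ is the image of a sphere which bounds a smooth ball in
the uniformizing chart at $q$. By naturality, $|\Gamma_q|$ times the right hand
side therefore vanishes modulo $16\pi^2\Z$. Thus
$n_i\in16\pi^2|\Gamma_q|^{-1}\Z$.

For $\eta\in C_c(B^k(R))$, the coarea formula gives
\[
\int_{T_i}\eta(u_i)\,Q\wedge\Phi_i
=\int\eta(z)\Big(n_i+\int_{B(q,\rho)}Q_Z+c_i(z)\Big)dz.
\]
The left hand side differs from $\int_{T_i}\eta(u_i)|Rm|^2dg_i$ by $o(1)$, so it
converges. Hence $n_i$ converges to some $e_q\in16\pi^2|\Gamma_q|^{-1}\Z$.
Subtracting the contribution of the regular set shows that the limit measure
restricts to $e_q\,dz$ on $B^k(R)\times\{q\}$. In particular, $e_q\geq0$ does not
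depend on $\rho$ or $R$, and \eqref{eq:slice} holds.

If $e_q=0$, then a diagonal sequence of rescalings at $(0,q)$ would converge to
$\C^{m-2}\times\C^2/\Gamma_q$ with energy tending to zero. This contradicts (F4).
\end{proof}

Set $\epsilon_0:=8\pi^2/N_0!$, with $N_0$ as in (F3). By Lemma \ref{lem:slices}
and \eqref{eq:GB}, every calibrated sequence with non-collapsing constant $v$
satisfies
\begin{equation}\label{eq:gap}
e_q\in2\epsilon_0\Z,\qquad\mu_Z(Z)\in2\epsilon_0\Z.
\end{equation}

\section{Proof of Theorem \ref{thm:cone}}\label{sec:proof}

By Proposition \ref{prop:calibrated} and Lemma \ref{lem:slices}, we may assume
that the sequence is calibrated, and that its energy measures converge to
$e\,dz\otimes\delta_0$ for some $e>0$. It suffices to construct a bubble tree with
$e=\sum_jE(Z_j)$ and to show that $e=\se(\Gamma)$. Indeed, the limit is then
independent of the subsequence.

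The pushforward by $u_i$ of $\sigma_i|_{B(p_i,3)}$ has total mass tending to zero.
By the weak $(1,1)$ inequality, there are $z_i\to0$ at which its maximal function
tends to zero. Replace $u_i$ by $u_i-z_i$, and move $p_i$ by a distance $o(1)$ so
that $u_i(p_i)=0$. We then have
\begin{equation}\label{eq:maximal}
\sup_{r>0}\,r^{-k}\sigma_i\big(B(p_i,2)\cap\{|u_i|<r\}\big)\to0.
\end{equation}

We will only rescale at points $x_i\in u_i^{-1}(0)$ which converge to the vertex.
If $r_i\to0$, then \eqref{eq:maximal} and the Lipschitz bound for $u_i$ show that
such a rescaling satisfies $\sigma_i\to0$ on balls of any fixed radius. It is
therefore calibrated as soon as it is split, and in that case we call $(x_i,r_i)$
a \emph{stage}. We also regard $(p_i,1)$ as a stage.

Suppose that a stage $(x_i,r_i)$ has limit $\R^k\times Z$, and that $q\in Z$ is
singular. We say that a stage $(x_i',r_i')$ \emph{lies over} $q$ if
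$r_i'/r_i\to0$ and $x_i'\to(0,q)$ in the rescaling at $(x_i,r_i)$.

\begin{Claim}\label{claim:mono}
If a stage with limit $\R^k\times Z'$ lies over $q$, then $\mu_{Z'}(Z')\le e_q$.
\end{Claim}

\begin{proof}
Fix a small $\rho$, and form the region $T_i=T_i(q,\rho,\rho)$ in the rescaling at
$(x_i,r_i)$. It is contained in the ball $B(p_i,2)$ of \eqref{eq:maximal}. Write
$|Rm|^2dg_i=Q\wedge\Phi_i+\sigma_i$, and use the coarea formula, \eqref{eq:slice}
and \eqref{eq:maximal}. In the original metric, this gives
\[
\int_{T_i\cap\{|u_i|<r_i'\}}|Rm|^2\le\big(\mu_Z(B(q,\rho))+o(1)\big)|B^k(r_i')|.
\]
For each $R<\infty$, the region $T_i$ contains $B(x_i',Rr_i')$ when $i$ is large.
Rescaling, and letting first $i$ and then $R$ tend to infinity, we obtain
$\mu_{Z'}(Z')\le\mu_Z(B(q,\rho))$. Now let $\rho\to0$.
\end{proof}

\begin{Claim}\label{claim:child}
Over each singular point $q$ of each stage there lies a stage whose limit
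$\R^k\times Z'$ is not flat and satisfies
\[
\mu_{Z'}(Z')=e_q,\qquad e_{q'}\le e_q-\epsilon_0
\quad\text{for every singular point }q'\in Z'.
\]
\end{Claim}

\begin{proof}
Rescale so that the given stage has scale $1$. Fix a continuous function
$\eta\ge0$ supported in $B^k(1)$ with $\int\eta=1$. Fix also a continuous function
$0\le\chi\le1$ which equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. For
$x\in u_i^{-1}(0)$, define
\[
\theta_i(x,r):=r^{-k}\int\eta\Big(\frac{u_i}r\Big)
\chi\Big(\frac{d(x,\cdot)}r\Big)|Rm|^2dg_i.
\]
This quantity is continuous in $(x,r)$ and scale invariant. By Lemma
\ref{lem:slices}, if $y_i\in u_i^{-1}(0)$ converge to $(0,y)$ in any stage with
limit $\R^k\times Y$, then for fixed $r$, measured at the scale of that stage,
\begin{equation}\label{eq:theta}
\mu_Y(B(y,r))\le\lim_{i\to\infty}\theta_i(y_i,r)\le\mu_Y(Y).
\end{equation}

Choose $q_i\in u_i^{-1}(0)$ converging to $(0,q)$. Choose $\rho>0$ so that $q$ is
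the only singular point in $B(q,2\rho)$, and set
$S_i:=u_i^{-1}(0)\cap\overline{B(q_i,\rho)}$. Let $r_i'$ be the smallest $r$ for
which
\[
\max_{S_i}\theta_i(\cdot,r)\ge e_q-\epsilon_0,
\]
and let $x_i'\in S_i$ attain this maximum at $r=r_i'$. We have
$e_q-\epsilon_0>0$ by \eqref{eq:gap}, while $\theta_i=O(r^4)$ on $S_i$ for fixed
$i$. Thus $r_i'>0$. Applying \eqref{eq:theta} to $q_i$ for every fixed $r$ shows
that $r_i'$ exists and tends to zero.

Near a regular point, (F1) bounds $Rm$ in $L^p$ for every $p$, so that
$\theta_i(x,r)\le Cr^{4-2n/p}$ for small $r$. Hence $x_i'$ cannot accumulate at a
regular point, and so $x_i'\to(0,q)$.

In the rescaling at $(x_i',r_i')$, the energy of the ball of radius $3$ is bounded
below, while its $\sigma_i$-measure tends to zero. By \eqref{eq:sigma}, there are
points
\begin{equation}\label{eq:witness}
y_i\in B(x_i',3r_i')\quad\text{with}\quad|\Phi_i|(y_i)\to1.
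\end{equation}
By Lemma \ref{lem:split}, $(x_i',r_i')$ is a stage over $q$. Let $\R^k\times Z'$ be
its limit. From \eqref{eq:theta} and Claim \ref{claim:mono}, we get
\[
e_q-\epsilon_0\le\mu_{Z'}(Z')\le e_q.
\]
Both $e_q$ and $\mu_{Z'}(Z')$ lie in $2\epsilon_0\Z$ by \eqref{eq:gap}, so they
are equal.

If $q'\in Z'$ is singular, choose $q_i'\in u_i^{-1}(0)$ converging to $(0,q')$ in
the new stage. These points lie in $S_i$ for large $i$, so
$\theta_i(q_i',r_i'/2)<e_q-\epsilon_0$ by the minimality of $r_i'$. Then
\eqref{eq:theta} gives $e_{q'}\le e_q-\epsilon_0$.

Finally, a flat ALE space is a cone and has at most one singular point. If $Z'$
were flat, we would have $\mu_{Z'}(Z')\le e_q-\epsilon_0$, which is a
contradiction.
\end{proof}

\begin{Claim}\label{claim:neck}
In Claim \ref{claim:child}, the groups $\Gamma_\infty(Z')$ and $\Gamma_q$ are
conjugate in $U(2)$.
\end{Claim}

\begin{proof}
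We keep the normalization of the previous proof. Let $t_i\to0$ be any sequence
with $t_i/r_i'\to\infty$. By \eqref{eq:witness} and Lemma \ref{lem:split}, a
subsequence of $(x_i',t_i)$ is a stage over $q$. Let $\R^k\times Z''$ be its limit,
with basepoint $(0,y)$. The point $y$ is singular, since otherwise (F1) would imply
that the limit at the smaller scale $r_i'$ is flat. So $(x_i',r_i')$ lies over $y$,
and two applications of Claim \ref{claim:mono} give
\[
e_q=\mu_{Z'}(Z')\le e_y\le\mu_{Z''}(Z'')\le e_q.
\]
Thus $\mu_{Z''}$ is concentrated at $y$. This means that $Z''$ is a flat cone with
vertex $y$, whose group has order at most $N_0$. There are finitely many such
groups up to conjugacy in $U(2)$, and the corresponding K\"ahler cones are
distinguished by their holonomy.

By a diagonal argument, there are two such sequences $t_i^-\le t_i^+$ whose limits
are the cones of $\Gamma_\infty(Z')$ and $\Gamma_q$, respectively. Every sequence
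$t_i\in[t_i^-,t_i^+]$ subconverges to one of our finitely many cones. So for large
$i$, the rescaling at each $t\in[t_i^-,t_i^+]$ is close to exactly one of them. If
the cones at the two endpoints were different, there would be
$t_i,t_i'\in[t_i^-,t_i^+]$ with $t_i/t_i'\to1$ at which the rescalings are close to
different cones. This is impossible, because these two sequences have the same
subsequential limits.
\end{proof}

We now construct the tree. Apply Claim \ref{claim:child} to the singular point of
the stage $(p_i,1)$, obtaining a bubble $Z_1$. Then apply it to each singular point
of $Z_1$, and continue in this way. Each bubble has finitely many singular points,
and the positive numbers $e_q$ drop by at least $\epsilon_0$ in each generation.
The process therefore stops, after finitely many passages to a subsequence. By
Claim \ref{claim:neck}, it produces a bubble tree $Z_1,\dots,Z_N$ whose root is
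asymptotic to $\C^2/\Gamma$.

The child $Z'$ at $q$ satisfies $e_q=E(Z')+\sum_{q'}e_{q'}$. Summing over the tree
gives $e=\sum_jE(Z_j)$. When we sum \eqref{eq:GB} or \eqref{eq:telescope} over the
tree, the term of each singular point cancels the term at infinity of the
corresponding child. Hence
\[
e=\sum_{j=1}^NE(Z_j)=32\pi^2\Big(1+\sum_{j=1}^Nb_2(Z_j)-\frac1{|\Gamma|}\Big)
=\se(\Gamma),
\]
which proves Theorem \ref{thm:cone}. \qed

\section{The Limiting Curvature Measure}\label{sec:defect}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite{JN}, the set $\cS$ is $k$-rectifiable with locally finite
$\cH^k$-measure. Moreover, at $\cH^k$-almost every $x\in\cS$, every tangent cone is
isometric to $\R^k\times\R^4/\Gamma$ for a nontrivial group $\Gamma$ acting freely
on $\mathbb S^3$.

A rectifiable metric space has density one almost everywhere \cite{Kir}. The
measure $\mu|_{X\setminus\cS}$ gives no mass to $\cS$, so its $k$-dimensional
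density vanishes at $\cH^k$-almost every point of $\cS$. By differentiation of
measures, for $\cH^k$-almost every $x\in\cS$ we therefore have
\begin{equation}\label{eq:density}
e(x)=\lim_{r\to0}\frac{\mu(B(x,r))}{|B^k(r)|}.
\end{equation}

Fix a point $x$ with these properties, and scales $r_j\to0$ realizing the given
tangent cone $\C^{m-2}\times\C^2/\Gamma_x$. Choose $i(j)\to\infty$ sufficiently
quickly, and $x_j\in M_{i(j)}$ sufficiently close to $x$. Then the sequence
$(M_{i(j)},r_j^{-2}g_{i(j)},x_j)$ is admissible and converges to this cone, and its
energy measures have the same limit as the rescaled measures $r_j^{-k}\mu$. The
periods of its K\"ahler forms lie in $r_j^{-2}a_{i(j)}\Z$, and
$r_j^{-2}a_{i(j)}\to\infty$.

Thus Theorem \ref{thm:cone} applies. Together with \eqref{eq:density}, it gives
$e(x)=\se(\Gamma_x)$. The bubble tree that it provides is a bubble tree at $x$ for
the original sequence, and satisfies the remaining identities.
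\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KE}]
Einstein metrics converge smoothly on $X\setminus\cS$, so the first statement
follows from Theorem \ref{thm:main}. For the second, recall that $p_1=c_1^2-2c_2$,
and integrate \eqref{eq:kahler} over $M_i$. We then pass to the limit, using
$|Rc_{g_i}|^2=n\lambda_i^2$, volume convergence, and
$\int_{M_i}|Rm|^2\to\mu(X)$.
\end{proof}

\end{document}
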